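# The Kolmogorov set of the hierarchical many-body problem has asymptotically full measure, for arbitrary masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $1+N$ bodies, in space or in the plane, on nested and widely spaced Keplerian ellipses. We prove that the proportion of initial conditions lying on analytic Diophantine invariant tori tends to one as the spacing grows. The spacing may be geometric or arbitrarily faster. The masses need not be small, and all eccentricities and inclinations are allowed. The result is also uniform as the planetary masses tend to zero.

## 1. Introduction

Let $N\ge2$, and let the masses be $m_0=\bar m_0$ and $m_j=\mu\bar m_j$ for $1\le j\le N$. The centre of mass is fixed. A *Kolmogorov torus* is a real-analytic, embedded, collision-free invariant torus on which the flow is analytically conjugate to a Diophantine translation. Its dimension is required to be $3N-1$ in space and $2N$ in the plane.

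### 1.1 Known results

Arnold's planetary theorem says that, for small $\mu$, quasi-periodic motions have positive measure near circular coplanar orbits. It was proved by Arnold [1] for the planar three-body problem, and in general by Herman and Féjoz [9]; see also [4]. The main measure estimates are the following.

* Pinzari [13, Theorems 3.1 and 5.1] (see also Chierchia–Pinzari [3]) treats well-spaced semimajor axes, with eccentricities and inclinations of small size $\epsilon$. For $\mu$ small and $\mu<c(\log\epsilon^{-1})^{-2b}$, she obtains Kolmogorov tori with relative measure at least $1-C(\sqrt\epsilon+\sqrt\mu\,(\log\epsilon^{-1})^b)$.
* For the spatial three-body problem and the planar many-body problem, [14, Theorem A] makes the estimate independent of $\epsilon<\epsilon_*$. It needs $\mu$ small and $\mu<c(\log\alpha^{-1})^{-4\beta}$, where $\alpha$ is the ratio of the semimajor axes.
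* For any $N$, [15, Theorem A] allows eccentricities in compact subsets of $(0,0.6627\ldots)$. It uses a particular super-exponential spacing with parameter $\alpha$, and needs $\mu$ smaller than a power of $\alpha$. The density is at least $1-\sqrt\alpha\,(\log\alpha^{-1})^p$.

For masses that are not small, invariant tori are known for three bodies: see Féjoz [8] in the plane and Zhao [19] in space. Around 2014 Féjoz announced the existence of KAM tori for any number of bodies with arbitrary masses and increasingly large semimajor axes; see the account in [2, §3]. I know of no published proof.

### 1.2 The new result

Let $M_j=m_0+\dots+m_j$. Let $x_j$ be the Jacobi vector from the barycentre of bodies $0,\dots,j-1$ to body $j$. The orbital elements of body $j$, such as its semimajor axis $a_j$, are those of $(x_j,\dot x_j)$ in the Kepler problem with attracting mass $M_j$.

Choose lengths $A_1<\dots<A_N$. Put $\alpha_j=A_j/A_{j+1}$ and $\alpha=\max_j\alpha_j$. Fix $\rho\in(5/6,1]$ and assume
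$$\alpha_{j+1}\le\alpha_j^{\rho}\qquad(1\le j\le N-2).\tag{1}$$
This includes the geometric spacing of [13, Theorem 3.1]. It puts no lower bound on $\alpha_{j+1}$ in terms of $\alpha_j$.

Let $\mathcal P$ be the set of **all** states with $A_j\le a_j\le2A_j$ for every $j$. In the scaled variables
$$\xi_j=x_j/A_j,\qquad\zeta_j=\sqrt{A_j/M_j}\;\dot x_j,$$
this is the fixed set $\{-\frac12\le\frac12|\zeta_j|^2-|\xi_j|^{-1}\le-\frac14\text{ for all }j\}$, which has finite volume. We use Lebesgue measure in these variables. It is proportional to Liouville measure.

**Theorem 1.** *Fix $N\ge2$, $\bar m_0,\dots,\bar m_N>0$ and $\rho\in(5/6,1]$. The following holds both in space and in the plane.*

*(a) For every $\varepsilon>0$ there is $\alpha_*>0$ with this property. For every $\mu\in(0,1]$ and all lengths satisfying (1) with $\alpha\le\alpha_*$, there is a compact union $\mathcal K$ of Kolmogorov tori such that*
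$$\operatorname{meas}(\mathcal P\setminus\mathcal K)\le\varepsilon\operatorname{meas}\mathcal P .$$

*(b) More precisely, there is an open set $\mathcal U\subset\mathcal P$ of full measure with this property. For each compact $Z\subset\mathcal U$ there are $c,C,\alpha_*>0$ such that, for the same range of parameters, $\mathcal K$ can be chosen with*
$$\operatorname{meas}(Z\setminus\mathcal K)\le C\alpha^c,$$
*and with $|a_j(t)/a_j(0)-1|\le C\alpha^c$ for all $t\in\mathbb R$ along every motion in $\mathcal K$.*

Taking $\mu=1$ gives in particular the existence statement announced by Féjoz.

**Corollary.** *For any number of bodies with any positive masses, the bounded, collision-free, quasi-periodic motions have positive measure.*

Theorem 1 removes three hypotheses of [13]:

* the smallness of the masses;
* the smallness of the eccentricities and inclinations;
* the logarithmic relation between the two.

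Nearly parabolic, highly inclined and retrograde orbits are all included. Part (a) also gives density tending to one in any fixed subset of $\mathcal P$ of positive measure, uniformly in $\mu\in(0,1]$. An example is the set where eccentricities and inclinations are less than a given $\epsilon$.

The small parameter here is $\alpha$. The theorem does not replace the estimates for $\mu\to0$ at fixed spacing, and the exponent $c$ is not optimized.

### 1.3 Method and credit

We add the bodies one at a time during a single KAM iteration. The interaction with a new body is switched on once the remainder of the inner system is smaller than that interaction. Perturbations are measured by their vector fields, relative to the slowest frequency in play. This makes $\mu$ cancel.

Several ideas are borrowed.

* The coordinates are Deprit's [6], in the planetary form of [13], recombined in a way similar to [5].
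* The integrability of the averaged quadrupole is due to Lidov, Kozai and Harrington [11, 12]. It was used for KAM purposes in [14, 15, 19].
* The non-degeneracy condition is that of Pyartli and Rüssmann [17, 18], as in [9].
* For other multi-scale KAM theorems see [10, 15]. Activating degrees of freedom successively, and weighting the symplectic form, are familiar from infinite-dimensional KAM theory; compare [7, 16].

The proof uses only textbook facts, such as Jacobi and Delaunay coordinates and the analytic Liouville–Arnold theorem.

## 2. A KAM theorem with nested time scales

### 2.1 Statement

Let $I$ be a set of $d$ indices. We use actions $y_a$ and angles $\phi_a$, $a\in I$, with symplectic form $\sum L_a\,dy_a\wedge d\phi_a$, where $L_a>0$. The vector field $X_F$ of a function $F$ is
$$\dot y_a=-L_a^{-1}\partial_{\phi_a}F,\qquad\dot\phi_a=L_a^{-1}\partial_{y_a}F .$$
Vectors carry the sup norm, except that $|k|=\sum|k_a|$ for $k\in\mathbb Z^I$. We write $E[r]$ for the open complex $r$-neighbourhood of $E\subset\mathbb R^I$, and $\mathbb T[s]$ for the strip $|\operatorname{Im}\phi|<s$. Hamiltonians are holomorphic, and real for real arguments. The average over all angles is $\langle F\rangle$.

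The **fixed data** are:

* the set $I$, an integer $N\ge2$, and sets $S_j\subset B_j\subset Y_j\subset I$ for $1\le j\le N-1$, where $B_j$ and $Y_j$ increase with $j$, $B_0=\emptyset$, and $S_j\cap B_{j-1}=\emptyset$;
* a compact box $D\subset\mathbb R^I$ with nonempty interior, and numbers $s>0$ and $C_0\ge1$;
* **linearly independent** functions $f_a$, $a\in I$, bounded and holomorphic on $D[2s]$ and real for real arguments.

The **variable data** are positive numbers $L_a,\nu_a,w_j,\eta_j,\delta$ and $R_1\le\dots\le R_{N-1}$, together with a Hamiltonian
$$H=K+V_1+\dots+V_{N-1}\quad\text{on}\quad U=D[2s]\times\mathbb T[2s].$$
The number $\nu_a$ will be the size of the frequency of $\phi_a$, and $w_j$ the size of $X_{V_j}$.

Let $\mathcal F_j$ be the class of functions with $\partial_{y_a}F=0$ for $a\notin Y_j$ and $\partial_{\phi_a}F=0$ for $a\notin B_j$. Put
$$\|F\|_j=\sup|X_F|+R_j^{-1}\sup|F|,\qquad t_a=\max\big(\{\nu_a\}\cup\{w_j:a\in Y_j\}\big).$$
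We assume the following on $U$.

**(H1)** $K=\sum_aK_a(y_a)$ with $|K_a'|\le C_0\nu_aL_a$. Also $V_j\in\mathcal F_j$ and $\|V_j\|_j\le C_0w_j$.

**(H2)** $V_j=V_j'+V_j''$, with both terms in $\mathcal F_j$ and $\|V_j''\|_j\le\eta_jw_j$. The average of $V_j'$ over the angles in $B_j\setminus(B_{j-1}\cup S_j)$ does not depend on the angles in $S_j$.

**(H3)** For each $j$ we have $\eta_j\le\delta$ and
$$\nu_a=t_a=w_j\ \ (a\in S_j),\qquad w_jt_a\le\eta_j\nu_a^2\ \ (a\in B_j\setminus S_j),\qquad w_jR_j\le\nu_aL_a\ \ (a\in Y_j\setminus B_j).$$
For $j\ge2$ we also have $\eta_{j-1}\ge\eta_j^{C_0}$ and $w_j\ge\eta_j^{C_0}w_{j-1}$.

**(H4)** $|(\nu_aL_a)^{-1}\partial_{y_a}\langle H\rangle-f_a|\le\delta$ for all $a$.

**Theorem 2.** *There are $\delta_0,c,C>0$, depending only on the fixed data, such that the following holds if $\delta\le\delta_0$. There are a compact set $E\subset D$ and a continuous map $\Phi:E\times\mathbb T^d\to\mathbb R^d\times\mathbb T^d$ with $|\Phi-\mathrm{id}|\le C\delta^c$. Each $\Phi(y,\cdot)$ is an analytic embedding that conjugates a Diophantine translation to the flow of $H$. Moreover,*
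$$\operatorname{meas}\big((D\times\mathbb T^d)\setminus\Phi(E\times\mathbb T^d)\big)\le C\delta^c .$$

### 2.2 Preliminaries

We use three elementary facts.

* Averaging over any set of angles does not increase $\|\cdot\|_j$.
* If $\Phi$ is symplectic, then $X_{F\circ\Phi}=(D\Phi)^{-1}X_F\circ\Phi$.
* If $\chi\in\mathcal F_j$, then $X_\chi$ commutes with $\partial_{y_a}$ for $a\notin Y_j$ and with $\partial_{\phi_a}$ for $a\notin B_j$. So its flow commutes with translations of the angles outside $B_j$, and composition with the flow preserves $\mathcal F_i$ for $i\ge j$.

Since $t_a\ge\nu_a$, (H3) gives
$$w_j\le\eta_j\nu_a\qquad(a\in B_j\setminus S_j).\tag{2}$$

**Lemma 3** (Pyartli, Rüssmann). *There are an integer $n_0\ge1$ and $\epsilon_0,C>0$ with this property. If $\|\tilde f-f\|_{C^{n_0}(D)}\le\epsilon_0$, $v\in\mathbb R^I$, $|v|\ge1$ and $0<\gamma\le1$, then*
$$\operatorname{meas}\{y\in D:|v\cdot\tilde f(y)|<\gamma\}\le C\gamma^{1/n_0}.$$

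*Proof.* We may assume $|v|=1$ and $\gamma$ small. The analytic function $v\cdot f$ is not identically zero. So at each $y\in D$ it has a nonzero directional derivative $\partial_e^n(v\cdot f)(y)$ of some order $n\ge0$.

By compactness, $D\times\{|v|=1\}$ is covered by finitely many products of balls, on each of which $|\partial_e^n(v\cdot f)|\ge2\beta>0$ for some fixed $e$ and some fixed $n\le n_0$. For small $\epsilon_0$ the lower bound $\beta$ holds for $\tilde f$.

If $n=0$, the sublevel set misses that ball. If $n\ge1$, use the elementary fact that $|u^{(n)}|\ge\beta$ on an interval implies $\operatorname{meas}\{|u|<\gamma\}\le C_n(\gamma/\beta)^{1/n}$. Apply it on segments parallel to $e$, and integrate. ∎

### 2.3 Proof of Theorem 2

**Parameters.** The steps of the iteration are indexed by the integers $l\ge l_1$. Put
$$\tau=n_0(3d+2),\qquad r_l=l^{-\tau-4},\qquad s_l=s+1/l,\qquad l_1=\lceil\delta^{-1/(4b)}\rceil ,$$
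where $b$ is chosen as follows.

We write $u\lesssim v$ for $u\le Cl^{b_0}v$, where $C$ and $b_0$ depend only on the fixed data and not on $b$. Only finitely many such estimates occur. Fix $b\ge b_0+\tau+7$ for all of them. Then take $\delta_0$ small, so that $l_1$ is as large as needed. In particular,
$$u\lesssim l^{-b}\quad\text{implies}\quad u\le l^{-\tau-6}.\tag{3}$$

*Stage $j$* consists of the steps $l_j\le l<l_{j+1}$, where $l_N=\infty$ and
$$l_j=l_{j-1}+1+\lceil(C_0+1)\log_2(1/\eta_j)\rceil\qquad(2\le j\le N-1).$$
By (H3), $l_j\le l_1+C\log(1/\eta_j)\le2\eta_j^{-1/(4b)}$. Hence
$$\eta_j\le l_j^{-2b}.\tag{4}$$

**Inductive statement.** Before step $l$ of stage $j$ we have a compact set $E_l\subset D$, the domain $U_l=E_l[r_l]\times\mathbb T[s_l]$, and a map $\Phi_l:U_l\to U$ such that
$$(K+V_1+\dots+V_j)\circ\Phi_l=h+P,\qquad h=K+h_1+\dots+h_j .$$
Here $P\in\mathcal F_j$, and each $h_i\in\mathcal F_i$ is independent of the angles. For $i>j$ define $h_i=\langle V_i\circ\Phi_l\rangle$. Put
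$$\omega_a=L_a^{-1}\partial_{y_a}h,\qquad\Omega^l_a=L_a^{-1}\partial_{y_a}(K+h_1+\dots+h_{N-1}),\qquad f^l_a=\Omega^l_a/\nu_a .$$
Let $\Pi$ denote the average over all angles outside $S_j$, and let $\epsilon_l=\sum_{l_1\le n<l}n^{-2}\le2/l_1$. We maintain the following on $U_l$, with a constant $C_1$ depending only on the fixed data.

**(I1)** $\Phi_l$ is a composition of time-one maps, one for each earlier step. The maps from stage $i$ have Hamiltonians in $\mathcal F_i$. Also $|\Phi_l-\mathrm{id}|\le\epsilon_l$ and $|D\Phi_l-\mathrm{Id}|\le\epsilon_l$.

**(I2)** $\|h_i\|_i\le(2C_0+\epsilon_l)w_i$ for $i\le j$.

**(I3)** $|\partial_yf^l|\le C_1+\epsilon_l$. On $E_l$, the map $f^l$ agrees with a map $\tilde f^l$ satisfying $\|\tilde f^l-f\|_{C^{n_0}(D)}\le C_1\delta+\epsilon_l$.

**(I4)** If $l=l_j$, then $\|P\|_j\le5C_0w_j$ and $\|\Pi P\|_j\le5\eta_jw_j$. If $l>l_j$, then
$$\|P\|_j\le2^{-(l-l_j-1)}(l_j+1)^{-b}w_j\le l^{-b}w_j .$$

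The last inequality holds because $(1+1/l_1)^b\le2$. Note that (I1) implies $\|F\circ\Phi_l\|_i\le2\|F\|_i$. In particular $\|h_i\|_i\le2C_0w_i$ for $i>j$.

**Opening stage $j$.** For $j=1$, take $E_{l_1}=D$, $\Phi_{l_1}=\mathrm{id}$ and $P^-=0$. Then (I3) follows from (H4) and Cauchy estimates.

For $j\ge2$, let $P^-$ be the remainder left by the last step of stage $j-1$. It satisfies the bound (I4) of that stage with $l=l_j$. So
$$\|P^-\|_j\le\|P^-\|_{j-1}\le\eta_j^{C_0+1}w_{j-1}\le\eta_jw_j .$$

In both cases, with $l=l_j$, add $h_j=\langle V_j\circ\Phi_l\rangle$ to $h$ and put
$$P=P^-+V_j\circ\Phi_l-h_j .$$
This does not change $\Omega^l$. It gives (I2) and $\|P\|_j\le5C_0w_j$.

The map $\Phi_l$ commutes with translations of all angles outside $B_{j-1}$. So the averaging property in (H2) also holds for $V_j'\circ\Phi_l$, and $\Pi(V_j'\circ\Phi_l)=\langle V_j'\circ\Phi_l\rangle$. Therefore
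$$\Pi P=\Pi P^-+\Pi(V_j''\circ\Phi_l)-\langle V_j''\circ\Phi_l\rangle .$$
This has norm at most $5\eta_jw_j$, so (I4) holds.

We now carry out step $l$ of stage $j$.

**Removing resonances.** For $k\ne0$ put $\nu(k)=\max_{k_a\ne0}\nu_a$ and $t(k)=\max_{k_a\ne0}t_a$. Define
$$E_{l+1}=\{y\in E_l:\ |k\cdot\Omega^l(y)|\ge\nu(k)l^{-\tau}\text{ for all }0<|k|\le l^3\}.$$
Apply Lemma 3 to $\tilde f^l$ with $v_a=k_a\nu_a/\nu(k)$. This gives
$$\operatorname{meas}(E_l\setminus E_{l+1})\le Cl^{3d-\tau/n_0}=Cl^{-2}.\tag{5}$$

We work on the domains $U^\theta=E_{l+1}[r_{l+\theta}]\times\mathbb T[s_{l+\theta}]$, $0\le\theta\le1$. They satisfy $U^0\subset U_l$ and $U^1=U_{l+1}$. A Cauchy estimate from $U^\theta$ to $U^{\theta+0.1}$ costs a fixed power of $l$.

Let $k$ be supported in $B_j$, with $0<|k|\le l^3$. By (I3), moving $y$ from $E_{l+1}$ by less than $r_l$ changes $k\cdot\Omega^l$ by at most $C\nu(k)l^{-\tau-1}$. For $i>j$ we have $B_j\subset B_i\setminus S_i$, so (2) and (4) give $|k\cdot(\omega-\Omega^l)|\le C\nu(k)l^{3-2b}$. Hence
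$$|k\cdot\omega|\ge\tfrac12\nu(k)l^{-\tau}\quad\text{on }U^0.\tag{6}$$

**The generating Hamiltonian.** Write $P=\sum P_k(y)e^{\mathrm ik\cdot\phi}$. Only $k$ supported in $B_j$ occur. Put
$$T=\sum_{0<|k|\le l^3}P_ke^{\mathrm ik\cdot\phi},\qquad\chi=\sum_{0<|k|\le l^3}\frac{P_k}{\mathrm i\,k\cdot\omega}\,e^{\mathrm ik\cdot\phi}.$$
Both belong to $\mathcal F_j$. The derivative of $h$ along $X_\chi$ is $-T$.

The key point is a bound for $X_\chi$ that involves no ratio of the weights $L_a$. Use the symmetry $L_a^{-1}\partial_{y_a}\omega_{a'}=L_{a'}^{-1}\partial_{y_{a'}}\omega_a$. It shows that the $k$-th Fourier coefficients of the $y_a$- and $\phi_a$-components of $X_\chi$ are
$$-\frac{L_a^{-1}k_aP_k}{k\cdot\omega}\qquad\text{and}\qquad\frac{L_a^{-1}\partial_{y_a}P_k}{\mathrm i\,k\cdot\omega}-\sum_{a'}\frac{(L_{a'}^{-1}k_{a'}P_k)\,\partial_{y_{a'}}\omega_a}{\mathrm i\,(k\cdot\omega)^2}.$$
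Up to factors of modulus one, $L_a^{-1}k_aP_k$ and $L_a^{-1}\partial_{y_a}P_k$ are Fourier coefficients of $X_P$. They are therefore bounded by $\|P\|_je^{-|k|s_l}$.

Also $|\partial_{y_{a'}}\omega_a|\lesssim t_{a'}$ on $U^{0.1}$. Indeed, $K$ contributes only if $a=a'$, and $h_i$ contributes only if $a'\in Y_i$; now use (H1), (I2) and a Cauchy estimate.

By (6), the $k$-th term of $X_\chi$ is thus $\lesssim\|P\|_j\,t(k)/\nu(k)^2$. There are two cases.

* If $k$ is supported in $S_j$, then $t(k)/\nu(k)^2=1/w_j$, and we may replace $P$ by $\Pi P$.
* Otherwise, by (2), the maximum $t(k)$ is attained at some $a\in B_j\setminus S_j$. Then $t(k)/\nu(k)^2\le t_a/\nu_a^2\le\eta_j/w_j$.

Sum over $k$ and use (I4) and (4). On $U^{0.1}$ we get
$$|X_\chi|\lesssim\frac{\|\Pi P\|_j+\eta_j\|P\|_j}{w_j}\lesssim\begin{cases}l^{-2b},&l=l_j,\\ l^{-b},&l>l_j.\end{cases}\tag{7}$$
On the same domain, the decay of the Fourier coefficients and the bound $s_l-s_{l+0.1}\ge1/(11l^2)$ give
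$$\|T\|_j\lesssim\|P\|_j,\qquad\|P-\langle P\rangle-T\|_j\lesssim e^{-l/22}\|P\|_j.\tag{8}$$

**The new Hamiltonian.** By (7) and (3), the flow $\varphi^t$ of $\chi$ maps $U^{0.3}$ into $U^{0.2}$ for $0\le t\le1$. Both $|\varphi^t-\mathrm{id}|$ and $|D\varphi^t-\mathrm{Id}|$ are $\lesssim\sup|X_\chi|$. So for any $F$ on $U^{0.1}$ and any $i$, Cauchy estimates for $F$ and $X_F$ give, on $U^{0.3}$,
$$\|F\circ\varphi^t-F\|_i\lesssim\|F\|_i\sup|X_\chi|.\tag{9}$$

Put $\Phi_{l+1}=\Phi_l\circ\varphi^1$. Then (I1) holds at $l+1$ by (3), and $|\Phi_{l+1}-\Phi_l|\le l^{-2}$. Moreover $(h+P)\circ\varphi^1=h+\langle P\rangle+P_+$, where
$$P_+=(P-\langle P\rangle-T)+(P\circ\varphi^1-P)-\int_0^1(T\circ\varphi^t-T)\,dt\ \in\mathcal F_j .$$
By (8) and (9),
$$\|P_+\|_j\lesssim\big(e^{-l/22}+\sup|X_\chi|\big)\|P\|_j .$$
If $l=l_j$, this gives $\|P_+\|_j\le(l+1)^{-b}w_j$. If $l>l_j$, it gives $\|P_+\|_j\le\frac12\|P\|_j$. This proves the bound (I4) of stage $j$ at $l+1$.

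Replace $h_j$ by $h_j+\langle P\rangle$. In both cases $\|\langle P\rangle\|_j\le\|\Pi P\|_j\le l^{-b}w_j$, so (I2) persists.

**The new frequencies.** Let $\Delta h_i\in\mathcal F_i$ be the change of $h_i$ in this step. Then
$$\|\Delta h_i\|_i\lesssim l^{-b}w_i\qquad\text{for every }i.$$
For $i<j$ there is no change. For $i=j$ this was just shown. For $i>j$, apply (9) to $V_i\circ\Phi_l$.

On $U^{0.4}$ we have
$$|(\nu_aL_a)^{-1}\partial_{y_a}\Delta h_i|\lesssim\|\Delta h_i\|_i/w_i .$$
For $a\in B_i$, use the vector field part of the norm and $w_i\le\nu_a$. For $a\in Y_i\setminus B_i$, use the other part of the norm, a Cauchy estimate, and $w_iR_i\le\nu_aL_a$. For $a\notin Y_i$ the left side vanishes.

So $f^{l+1}-f^l$ and its derivatives up to order $n_0$ are $\lesssim l^{-b}$ on $U^{0.5}$. Take a smooth cutoff $\Upsilon$ that equals $1$ on $E_{l+1}$, is supported within distance $r_{l+1}/2$ of $E_{l+1}$, and has $C^{n_0}$ norm at most $Cr_{l+1}^{-n_0}$. Put
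$$\tilde f^{l+1}=\tilde f^l+\Upsilon\,(f^{l+1}-f^l).$$
By (3), (I3) holds at $l+1$. This completes the induction.

**The limit.** Let $E=\bigcap E_l$. By (5), $\operatorname{meas}(D\setminus E)\le C/l_1$. On $E\times\mathbb T[s]$ the maps $\Phi_l$ converge uniformly to a map $\Phi$, holomorphic in $\phi$, with $|\Phi-\mathrm{id}|\le2/l_1$. By (I1), the angular part of $\Phi(y,\cdot)$ is $C^1$-close to the identity. So $\Phi(y,\cdot)$ is an embedding.

On $E$ we have $\Omega^l\to\Omega$, with $|\Omega_a-\Omega^l_a|\le\nu_al^{-\tau-4}$ by (3). Given $k\ne0$, take $l=\max(l_1,|k|)$. The definition of $E_{l+1}$ gives
$$|k\cdot\Omega|\ge\tfrac12\nu(k)\max(l_1,|k|)^{-\tau}.$$
So $\Omega(y)$ is Diophantine.

In the last stage, $X_H\circ\Phi_l=D\Phi_l\,\big((0,\Omega^l)+X_P\big)$ and $X_P\to0$. In the limit, $X_H\circ\Phi=\partial_\phi\Phi\,\Omega$. This is the required conjugacy.

Each $\Phi_l$ is injective and preserves volume on the real domain. Every open neighbourhood of the compact set $\Phi(E\times\mathbb T^d)$ contains $\Phi_l(E\times\mathbb T^d)$ for large $l$. Hence
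$$\operatorname{meas}\Phi(E\times\mathbb T^d)\ge\operatorname{meas}(E\times\mathbb T^d).$$
This set lies within $2/l_1$ of $D\times\mathbb T^d$. So it covers $D\times\mathbb T^d$ up to measure $C/l_1$. Theorem 2 follows with $c=1/(4b)$. ∎

## 3. The many-body Hamiltonian

We treat the spatial problem first. From now on, constants are independent of $\mu\in(0,1]$ and of the lengths $A_j$, and $\alpha$ is small.

### 3.1 Expansion and scales

Put
$$\sigma_j=\frac{\bar m_jM_{j-1}}{M_j},\qquad L_j=\sigma_j\sqrt{M_jA_j},\qquad n_j=\sqrt{M_j/A_j^3},$$
and, for $j<N$,
$$\kappa_j=\frac{L_j}{L_{j+1}},\qquad w_j=\frac{\mu\,\bar m_{j+1}\sigma_jA_j^2}{8A_{j+1}^3L_j}.$$
The numbers $M_j$ and $\sigma_j$ are bounded above and away from zero. So $\kappa_j\asymp\alpha_j^{1/2}$ and $w_j\asymp\mu A_j^{3/2}A_{j+1}^{-3}$.

Set $c_0=3-5/(2\rho)\in(0,\frac12]$. Using (1) in the last inequality, we find
$$\frac{w_j}{n_{j+1}}\le C\alpha_j^{3/2},\qquad\frac{w_j}{w_{j-1}}\asymp\frac{\alpha_j^3}{\alpha_{j-1}^{3/2}},\qquad\frac{w_j}{\kappa_{j-1}^2w_{j-1}}\asymp\frac{\alpha_j^3}{\alpha_{j-1}^{5/2}}\le\alpha_j^{c_0}.\tag{10}$$
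In particular $n_1>n_2>\cdots$ and $w_1>\kappa_1^2w_1>w_2>\kappa_2^2w_2>\cdots$.

Divide the energy and the symplectic form by $\mu$, which does not change the motion. The form becomes $\sum L_j\,d\zeta_j\wedge d\xi_j$. The Hamiltonian becomes $H=K+V_1+\dots+V_{N-1}$, where
$$K=\sum_{j=1}^Nn_jL_j\Big(\frac{|\zeta_j|^2}2-\frac1{|\xi_j|}\Big),\qquad V_j=\bar m_{j+1}\sum_{i=0}^jm_i\Big(\frac1{|x_{j+1}|}-\frac1{|x_{j+1}-z_i|}\Big).$$
In $V_j$, the vector $z_i$ is the position of body $i$ relative to the barycentre of bodies $0,\dots,j$:
$$z_i=\frac{M_{i-1}}{M_i}x_i-\sum_{i<k\le j}\frac{m_k}{M_k}x_k .$$
For $i=0$ the first term is absent, so the coefficients of $z_0$ are $O(\mu)$.

The Jacobi vectors satisfy $\sum_{i\le j}m_iz_i=0$ and $\sum_{i\le j}m_i\,z_i\otimes z_i=\mu\sum_{i=1}^j\sigma_i\,x_i\otimes x_i$. So the Taylor expansion of $V_j$ begins with the quadrupole
$$V_j^{\rm q}=-\mu\bar m_{j+1}\sum_{i=1}^j\sigma_i\,\frac{3(x_i\cdot x_{j+1})^2-|x_i|^2|x_{j+1}|^2}{2|x_{j+1}|^5}.\tag{11}$$

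Let $x_1,\dots,x_j$ be complex vectors of size $O(A_j)$. Let $\xi_{j+1}$ lie in a small complex neighbourhood of a compact subset of $\mathbb R^3\setminus\{0\}$. On this domain the holomorphic extensions satisfy
$$|V_j^{\rm q}|\le Cw_jL_j,\qquad|V_j-V_j^{\rm q}|\le C\alpha_jw_jL_j.\tag{12}$$

In the variables $(\xi,\zeta)$, the nonzero components of $X_{V_j^{\rm q}}$ are $-(A_i/L_i)\partial_{x_i}V_j^{\rm q}$ for $i\le j+1$. Cauchy estimates bound them by $Cw_j(A_i/L_i)(L_j/A_j)$ for $i\le j$, and by $C\kappa_jw_j$ for $i=j+1$. Note that $A_i/L_i\asymp A_i^{1/2}$. The same argument applies to the remainder, so
$$|X_{V_j^{\rm q}}|\le Cw_j,\qquad|X_{V_j-V_j^{\rm q}}|\le C\alpha_jw_j.\tag{13}$$

### 3.2 Coordinates

*Block $j$* consists of the angles $(\ell_j,g_j,\theta_j)$ and the actions
$$(\Lambda_j,\Psi_j,\Theta_j)=L_j(\lambda_j,\psi_j,\vartheta_j).$$
The scaled actions range over a compact subset of $\Delta=\{|\vartheta_j|<\psi_j<\lambda_j\text{ for all }j\}$.

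Put $\Gamma_1=\Psi_1$ and $\Gamma_{j+1}=\Psi_{j+1}-\Theta_j$. For $j<N$, consider the triangle with sides $\Psi_j$, $\Gamma_{j+1}$ and $\Psi_{j+1}$. Let $\iota_j$ and $\beta_j$ be the angles that the side $\Psi_{j+1}$ makes with the sides $\Psi_j$ and $\Gamma_{j+1}$, respectively. Explicitly,
$$\cos\iota_j=\frac{\vartheta_j}{\psi_j}+\kappa_j\frac{\psi_j^2-\vartheta_j^2}{2\psi_j\psi_{j+1}},\qquad\sin\beta_j=\frac{\kappa_j\psi_j\sin\iota_j}{\psi_{j+1}-\kappa_j\vartheta_j},\tag{14}$$
with $\iota_j\in(0,\pi)$ and $\beta_j$ small. Put also $\iota_N=\arccos(\vartheta_N/\psi_N)$.

Let $\mathcal R_x$ and $\mathcal R_z$ be the rotations about the coordinate vectors $\mathbf e_x$ and $\mathbf e_z$. Define $F_{N+1}=\mathrm{Id}$ and
$$F_j=F_{j+1}\mathcal R_z(\theta_j)\mathcal R_x(\iota_j)\mathcal R_z(g_j),$$
$$O_1=F_1,\qquad O_{j+1}=F_{j+1}\mathcal R_z(\theta_j)\mathcal R_x(-\beta_j)\mathcal R_z(-\theta_j).$$
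Place body $j$ at mean anomaly $\ell_j$ on the Kepler ellipse with $a_j=A_j\lambda_j^2$, $\sqrt{1-e_j^2}=\Gamma_j/\Lambda_j$, pericentre direction $O_j\mathbf e_x$ and oriented normal $O_j\mathbf e_z$.

This defines a map $\Xi_\kappa$ from the scaled actions and the angles to $(\xi,\zeta)$. It depends on the parameters only through $\kappa=(\kappa_1,\dots,\kappa_{N-1})$.

**Lemma 4.**

*(i) $\Xi_\kappa$ is jointly analytic in its arguments and in $\kappa$ near $0$. The map $\Xi_0$ is a diffeomorphism of $\Delta\times\mathbb T^{3N}$ onto an open subset of full measure of the set of states with $N$ elliptic orbits.*

*(ii) $\Xi_\kappa$ pulls the symplectic form back to $\sum_jL_j(d\lambda_j\wedge d\ell_j+d\psi_j\wedge dg_j+d\vartheta_j\wedge d\theta_j)$.*

*(iii) In these coordinates $K=-\sum n_jL_j/(2\lambda_j^2)$. The functions $V_j$ and $V_j^{\rm q}$ depend only on blocks $1,\dots,j$ and on $\lambda_{j+1},\psi_{j+1},\ell_{j+1}$. They involve only $\kappa_1,\dots,\kappa_j$.*

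*Proof.* (i) Analyticity is clear from (14). At $\kappa=0$ we have $\beta_j=0$, $O_j=F_j$ and $\Gamma_j/L_j=\psi_j$. So block $N$ consists of the scaled Delaunay elements of orbit $N$. For $j<N$, block $j$ consists of the scaled Delaunay elements of orbit $j$ in the frame $O_{j+1}$. These are coordinates as long as $0<e_j<1$ and $0<\iota_j<\pi$ for all $j$.

(ii) For a rotation-valued function $O$, define a vector-valued one-form $\varpi(O)$ by $dO\,O^{-1}v=\varpi(O)\times v$. Then $\varpi(OO')=\varpi(O)+O\varpi(O')$.

Put $\mathbf C_j=\Gamma_jO_j\mathbf e_z$. If $O_j=\mathcal R_z(\theta)\mathcal R_x(\iota)\mathcal R_z(g)$, then $\mathbf C_j\cdot\varpi(O_j)=\Gamma_j\,dg+\Gamma_j\cos\iota\,d\theta$. Since Delaunay's coordinates are symplectic, the symplectic form is the differential of
$$\sum_j\big(\Lambda_j\,d\ell_j+\mathbf C_j\cdot\varpi(O_j)\big).$$

Put $\mathbf G_j=\Psi_jF_j\mathbf e_z$. Then $\mathbf G_1=\mathbf C_1$, and the triangle gives $\mathbf G_j+\mathbf C_{j+1}=\mathbf G_{j+1}$. Both summands are orthogonal to the axis $F_{j+1}\mathcal R_z(\theta_j)\mathbf e_x$ of the rotations by $\iota_j$ and $-\beta_j$. Hence
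$$\mathbf G_j\cdot\varpi(F_j)+\mathbf C_{j+1}\cdot\varpi(O_{j+1})=\mathbf G_{j+1}\cdot\varpi(F_{j+1})+\Psi_j\,dg_j+(\Psi_{j+1}-\Gamma_{j+1})\,d\theta_j .$$
Also $\mathbf G_N\cdot\varpi(F_N)=\Psi_N\,dg_N+\Theta_N\,d\theta_N$. Summing gives
$$\sum_j\mathbf C_j\cdot\varpi(O_j)=\sum_j(\Psi_j\,dg_j+\Theta_j\,d\theta_j).$$

(iii) The formula for $K$ is the usual Kepler energy. The functions $V_j$ and $V_j^{\rm q}$ are rotation invariant. The vectors $F_{j+1}^{-1}\xi_i$, $i\le j+1$, depend only on the listed quantities. ∎

### 3.3 Averages

Let $\mathbf n=O_{j+1}\mathbf e_z$. Let $b=A_{j+1}\lambda_{j+1}\Gamma_{j+1}/L_{j+1}$ be the semiminor axis of orbit $j+1$. If $v$ is the true anomaly on that orbit, then
$$|x_{j+1}|^{-3}\,d\ell_{j+1}=b^{-3}(1+e_{j+1}\cos v)\,dv .$$
So the average of (11) over $\ell_{j+1}$ is
$$\frac{\mu\bar m_{j+1}}{4b^3}\sum_{i=1}^j\sigma_i\big(3(x_i\cdot\mathbf n)^2-|x_i|^2\big).\tag{15}$$
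Changing $\theta_j$ rotates $x_1,\dots,x_j$ and $\mathbf n$ together about $F_{j+1}\mathbf e_z$. Therefore **(15) is exactly independent of $\theta_j$**.

Let $V_j^0$ be the term $i=j$ of (11), composed with $\Xi_0$ in place of $\Xi_\kappa$. On a small complex neighbourhood of a compact subset of $\Delta\times\mathbb T^{3N}$, (12) and Lemma 4 give
$$|V_j-V_j^0|\le C\alpha^{1/2}w_jL_j,\qquad|V_1-V_1^0|\le C\alpha_1^{1/2}w_1L_1.\tag{16}$$

To average $V_j^0$, write $x_j=O_j(X,Y,0)$. At $\kappa=0$ we have $x_j\cdot\mathbf n=\sin\iota_j\,(X\sin g_j+Y\cos g_j)$. The averages of $X^2$, $Y^2$ and $XY$ over $\ell_j$ are $\frac12a_j^2(1+4e_j^2)$, $\frac12a_j^2(1-e_j^2)$ and $0$. So the average of $3(x_j\cdot\mathbf n)^2-|x_j|^2$ is
$$\tfrac12a_j^2\big[3\sin^2\iota_j\,(1-e_j^2+5e_j^2\sin^2g_j)-2-3e_j^2\big].$$
Hence the average of $V_j^0$ over $\ell_j$ and $\ell_{j+1}$ is
$$w_jL_j\,\frac{\lambda_j^4}{\lambda_{j+1}^3\psi_{j+1}^3}\,W\Big(\frac{\psi_j}{\lambda_j},\frac{\vartheta_j}{\lambda_j},g_j\Big),\tag{17}$$
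where
$$W(p,q,g)=1-3q^2-3\mathcal E,\qquad\mathcal E=(1-p^2)\big(2-5(1-q^2/p^2)\sin^2g\big).$$

For $j\ge2$ the angle $g_j$ turns much faster than the rate $w_j$, because of the bodies inside orbit $j$. So we shall only need the average of $W$ over $g$:
$$W_j(p,q):=\tfrac12(5-3p^2)(1-3q^2/p^2)\qquad(j\ge2).\tag{18}$$
For $j=1$ we need action-angle variables for $W$ itself.

## 4. The innermost pair

Let $\mathcal M=\{|\vartheta|<\psi<\lambda\}\times\mathbb T^3$, with the form $d\lambda\wedge d\ell+d\psi\wedge dg+d\vartheta\wedge d\theta$. Regard $W$ as a function on $\mathcal M$, with $p=\psi/\lambda$ and $q=\vartheta/\lambda$.

**Lemma 5.** *An open subset $\mathcal M'\subset\mathcal M$ of full measure is covered by analytic symplectic charts $(\lambda,J,\vartheta,\ell',g',\theta')\in(\text{open box})\times\mathbb T^3$ with these properties:*

* *$\lambda$ and $\vartheta$ are unchanged, and translation in $\ell'$ is translation in $\ell$;*
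* *$W=W_1(J/\lambda,\vartheta/\lambda)$ for an analytic function $W_1$;*
* *the partial derivatives $\partial_1W_1$ and $\partial_2W_1$ are linearly independent on every nonempty open set.*

*Proof.* Put $z=1-p^2$ and $u=5z\big(1-q^2/(1-z)\big)$, so that $\mathcal E=2z-u\sin^2g$. Fix $q$ with $0<|q|<1$. On the cylinder $0<z<1-q^2$, $g\in\mathbb T$, we have $0<u\le5z$. The function $\mathcal E$ extends continuously to the two boundary circles, with values $0$ and $2(1-q^2)$.

A critical point of $\mathcal E$ must have $\cos g=0$ and $1-z=\sqrt{5/3}\,|q|$. Such points exist only if $q^2<3/5$. There $\mathcal E$ takes its minimum $\mathcal E_*(q)=-(\sqrt3-\sqrt5|q|)^2$. If $q^2\ge3/5$, then $\mathcal E>0$.

Remove the closed null set where $q=0$, or $\mathcal E=0$, or $\mathcal E$ is critical. Call the rest $\mathcal M'$. On the corresponding part of $(p,q,g)$-space, the map $(q,\mathcal E)$ is a proper submersion onto the union of the four connected open sets
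$$\{0<\pm q<1,\ 0<\mathcal E<2(1-q^2)\},\qquad\{0<\pm q<\sqrt{3/5},\ \mathcal E_*(q)<\mathcal E<0\}.$$
Its fibres are finite unions of closed curves $\gamma$. By Ehresmann's fibration theorem, the space of these curves is a finite covering of each of the four sets.

The functions $\lambda,\vartheta,W$ commute and are independent on $\mathcal M'$. The components of their level sets are the tori $\gamma\times\mathbb T^2$. The Liouville–Arnold theorem gives analytic action-angle charts with actions $\lambda$, $\vartheta$ and
$$J=\frac\lambda{2\pi}\oint_\gamma p\,dg .$$
The ratio $J/\lambda$ is a function of $(q,W)$ with nonzero $W$-derivative. Translations in $\ell$ and in $\ell'$ are both the flow of $\lambda$. This proves the first two properties, with $\partial_1W_1\ne0$.

For the third, take $\lambda=1$ and consider the flow of $-W/3=\mathcal E+q^2-\frac13$. Let $T_\gamma$ be the period of $\gamma$, and let $\Delta\theta$ be the advance of $\theta$ in one period. Differentiating the action integral at fixed $W$ gives
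$$|\Delta\theta|=2\pi|\partial_qJ|=2\pi|\partial_2W_1/\partial_1W_1| .$$
So it suffices to show that $|\Delta\theta|$ is nowhere locally constant.

Hamilton's equations give
$$\dot\theta=2q\Big(1+\frac{5z\sin^2g}{1-z}\Big),\qquad\dot z=-4pu\sin g\cos g .$$
Thus $|\Delta\theta|\ge2|q|T_\gamma$ and $|\dot z|\le10z$. Eliminating $g$ gives
$$\dot z^2=16(2z-\mathcal E)\big(\mathcal E+(3-5q^2-\mathcal E)z-3z^2\big).$$

In any of the four sets, take $|q|=\frac12$ and let $\mathcal E\to0$. The roots of the cubic are
$$\mathcal E/2,\qquad-\tfrac47\mathcal E+O(\mathcal E^2),\qquad\tfrac7{12}+O(\mathcal E).$$
Exactly two of them are positive. The function $z$ is not constant on $\gamma$, because $u>0$ leaves only finitely many $g$ for given $z$ and $\mathcal E$. So its minimum and maximum on $\gamma$ are these two roots. Thus $z$ travels from $O(|\mathcal E|)$ to about $7/12$. Since $|\dot z|\le10z$, we get $T_\gamma\to\infty$ for every curve $\gamma$ in the fibre.

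Hence the analytic function $|\Delta\theta|$ is unbounded on every connected component of the covering. So it is not constant on any nonempty open set. ∎

## 5. Proof of Theorem 1

### 5.1 Set-up

Let $\mathcal U$ be the set of interior points of $\mathcal P$ that lie in the image of $\Xi_0$ and have block 1 in $\mathcal M'$. By Lemmas 4 and 5, it is open and of full measure in $\mathcal P$.

Use a chart of Lemma 5 on block 1, and rename $(J,\ell',g',\theta')$ as $(\psi_1,\ell_1,g_1,\theta_1)$. Let $\widehat\Xi_\kappa$ be the resulting coordinate map. By Lemma 4(iii), $H$ does not depend on $(\vartheta_N,\theta_N)$. So these two variables are constant in time.

Take a compact box $D\times D'$ in the action domain of $\widehat\Xi_0$, where $D'$ is an interval for $\vartheta_N$. For small $\kappa$, the map $\widehat\Xi_\kappa$ embeds a fixed neighbourhood of $D\times D'\times\mathbb T^{3N}$. On a fixed complex neighbourhood, its Jacobian matrix and the inverse of that matrix are bounded uniformly in $\kappa$. So (13) also holds in the new coordinates. We choose $s$ so small that (12), (13) and (16) hold on $D[3s]\times\mathbb T[3s]$.

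We apply Theorem 2 with $d=3N-1$, naming each index after its angle:
$$I=\{\ell_1,\dots,\ell_N,\ g_1,\dots,g_N,\ \theta_1,\dots,\theta_{N-1}\},$$
$$B_j=\{\ell_1,\dots,\ell_{j+1},\ g_1,\dots,g_j,\ \theta_1,\dots,\theta_j\},\qquad Y_j=B_j\cup\{g_{j+1}\},$$
$$S_1=\{g_1,\theta_1\},\qquad S_j=\{\theta_j\}\quad(j\ge2).$$
Indices in block $j$ have weight $L_j$. Put
$$R_j=L_j,\qquad\eta_j=\alpha_j^{c_0/2},\qquad\delta=\alpha^{c_0/2}.$$
Write $p_j=\psi_j/\lambda_j$ and $q_j=\vartheta_j/\lambda_j$. With $W_j$ from (18) or Lemma 5, put
$$Q_j=\lambda_j^4\lambda_{j+1}^{-3}\psi_{j+1}^{-3}\,W_j(p_j,q_j).$$
The table defines $\nu_a$ and $f_a$. The values of $t_a$ follow from (10).

| $a$ | $\nu_a$ | $t_a$ | $f_a$ |
|---|---|---|---|
| $\ell_j$ | $n_j$ | $n_j$ | $\lambda_j^{-3}$ |
| $g_1$ | $w_1$ | $w_1$ | $\partial_{\psi_1}Q_1=\lambda_1^3\lambda_2^{-6}\,p_2^{-3}\,\partial_1W_1$ |
| $\theta_j$ | $w_j$ | $w_j$ | $\partial_{\vartheta_j}Q_j=\lambda_j^3\lambda_{j+1}^{-6}\,p_{j+1}^{-3}\,\partial_2W_j$ |
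| $g_{j+1}$ | $\kappa_jw_j$ | $w_j$ | $\partial_{\psi_{j+1}}Q_j=-3\lambda_j^4\lambda_{j+1}^{-7}\,p_{j+1}^{-4}\,W_j$ |

### 5.2 Checking the hypotheses

**Linear independence.** Use $(\lambda,p,q)$ as independent variables. Each $f_a$ is a Laurent monomial in $\lambda$ times a nonzero analytic function of $(p,q)$. The monomials are pairwise distinct, except that $f_{g_1}$ and $f_{\theta_1}$ share one. These two functions are independent by Lemma 5. So all the $f_a$ are linearly independent.

**(H1)** follows from Lemma 4(iii), (12) and (13).

**(H2).** For $j\ge2$, take $V_j'=V_j^{\rm q}$. By (12) and (13), $\|V_j''\|_j\le C\alpha_jw_j\le\eta_jw_j$. The angles to be averaged are $\ell_{j+1}$ and $g_j$. The average is independent of $\theta_j$ by (15).

For $j=1$, take $V_1'=V_1^0$. All weights are at least $L_1$. So (16) and a Cauchy estimate give $\|V_1''\|_1\le C\alpha_1^{1/2}w_1\le\eta_1w_1$. The angles to be averaged are $\ell_1$ and $\ell_2$. By (17) and Lemma 5 the average is $w_1L_1Q_1$, which contains no angle.

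**(H3).** The conditions for $a\in S_j$ and for $a=g_{j+1}$ hold with equality.

For $a\in B_j\setminus S_j$, the number $\nu_a^2/t_a$ is either $n_i$ with $i\le j+1$, or one of $w_i$ and $\kappa_i^2w_i$ with $i<j$. By (10) and the orderings stated after it,
$$w_jt_a/\nu_a^2\le C\alpha_j^{c_0}\le\eta_j .$$

Finally, (1) gives $\eta_{j-1}\ge\eta_j^{1/\rho}$, and (10) gives $w_j/w_{j-1}\ge\alpha_j^4=\eta_j^{8/c_0}$. So any sufficiently large $C_0$ works.

**(H4).** By (16)–(18) and Lemma 5,
$$\langle V_j\rangle=w_jL_j\big(Q_j+O(\alpha^{1/2})\big).$$
By Cauchy estimates this may be differentiated on $D[2s]$. Consider $L_a^{-1}\partial_{y_a}\langle H\rangle$.

* Let $a=\ell_j$. The term $K$ contributes $n_j\lambda_j^{-3}$. Only the $V_i$ with $i\ge j-1$ contribute further. By (H1) and (10), each gives $O(w_i)=O(\alpha^{3/2}n_j)$.
* Let $a\in S_j\cup\{g_{j+1}\}$. The terms $K$ and $V_i$ with $i<j$ contribute nothing. The term $V_j$ contributes $\nu_a(f_a+O(\alpha^{1/2}))$. By (H1) and (10), each $V_i$ with $i>j$ gives $O(w_{j+1})=O(\alpha^{c_0}\nu_a)$.

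So the error in (H4) is $O(\alpha^{c_0})$, which is at most $\delta$ for small $\alpha$.

### 5.3 Conclusion in space

The fixed data do not depend on $\mu$ or on the $A_j$. So Theorem 2 applies for all $\mu\in(0,1]$ once $\alpha$ is small. The set
$$\widehat\Xi_\kappa\big(\Phi(E\times\mathbb T^{3N-1})\times D'\times\mathbb T\big)$$
is a compact union of invariant $(3N-1)$-dimensional tori, one for each $y\in E$ and each value of $(\vartheta_N,\theta_N)$. It covers $\widehat\Xi_\kappa(D\times D'\times\mathbb T^{3N})$ up to measure $C\alpha^c$.

On each torus, $\lambda_j=\sqrt{a_j/A_j}$ varies by at most $C\alpha^c$. There are no collisions, because the $|\xi_j|$ are bounded above and away from zero and $\alpha$ is small. So these are Kolmogorov tori.

A compact set $Z\subset\mathcal U$ is covered by finitely many of the open sets $\widehat\Xi_0(\operatorname{int}(D\times D')\times\mathbb T^{3N})$. Since $\widehat\Xi_\kappa\to\widehat\Xi_0$ in $C^1$, the corresponding sets for $\widehat\Xi_\kappa$ still cover $Z$ when $\alpha$ is small. Let $\mathcal K$ be the union of the sets of tori from these charts. This proves (b).

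For (a), choose $Z$ with $\operatorname{meas}(\mathcal P\setminus Z)\le\frac\varepsilon2\operatorname{meas}\mathcal P$, and then take $\alpha_*$ small.

### 5.4 The planar problem

Let $\Gamma_j$ now be the signed angular momentum of orbit $j$, and let $\gamma_j$ be the longitude of its pericentre. Put
$$\Psi_j=\Gamma_1+\dots+\Gamma_j,\qquad g_j=\gamma_j-\gamma_{j+1}\quad(j<N),\qquad g_N=\gamma_N .$$
Then $\sum\Gamma_j\,d\gamma_j=\sum\Psi_j\,dg_j$ and $\Gamma_{j+1}/L_{j+1}=\psi_{j+1}-\kappa_j\psi_j$. So Lemma 4 holds on $\{0<|\psi_j|<\lambda_j\}\times\mathbb T^{2N}$, with the variables $\vartheta_j$ and $\theta_j$ deleted.

Since $x_j\cdot\mathbf n=0$, formula (17) holds with $|\psi_{j+1}|$ in place of $\psi_{j+1}$ and with $W=3p^2-5$. This contains no angle, so Lemma 5 is not needed.

Delete the indices $\theta_j$. Take $W_j=3p^2-5$ for all $j$, $S_1=\{g_1\}$, and $S_j=\emptyset$ for $j\ge2$. The remaining rows of the table are unchanged, up to constant signs in $f_a$. Their monomials in $\lambda$ are pairwise distinct, so the $f_a$ are linearly independent. The checks of (H1)–(H4) and the argument of §5.3 apply as written, and give tori of dimension $2N$. ∎
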